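\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\def\p{\partial}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\inn{{\rm in}}
\def\out{{\rm out}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Metrics on the unit ball with prescribed horizons]
{Asymptotically hyperbolic metrics on the unit ball with prescribed horizons and exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every asymptotically hyperbolic metric with scalar curvature $-6$, given outside finitely many stable minimal spheres in the unit ball, extends smoothly to the whole ball with scalar curvature $-6$. There are also such metrics on the ball which equal the anti-de Sitter-Schwarzschild metric of any given mass up to any given depth behind its horizons. More generally, all vacuum initial data bounded by stable marginally outer trapped spheres, degenerate or not, can be filled in by vacuum balls. If the cosmological constant is negative, this holds in all dimensions $n\ge3$ and for fill-ins of any topology, apart from an explicit rigid family of horizons.
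\end{abstract}

\maketitle

\section{Introduction}

Vacuum initial data may contain a horizon although their topology is trivial. Asymptotically flat and scalar flat metrics on $\R^3$ with minimal spheres are constructed in \cite{BM}, \cite{M1} and \cite{Co}. The asymptotically hyperbolic (AH) counterpart is due to Shi and Tam \cite{ST}. Given $M>0$ and $\delta>0$, they find an AH metric with $R=-6$ on the open unit ball $\mathbf D\subset\R^3$ which is conformal to the hyperbolic metric near infinity, has mass within $\delta$ of $M$, and contains nested spheres with mean curvature $-2$, $0$ and $2$. For examples with many horizons, see \cite{LSW}.

In these works the geometry outside the horizons is an outcome of the construction, and one can prescribe it only approximately. Exact results are known for special exteriors. The gluing of Chru\'sciel and Delay \cite{CD} produces AH metrics which are anti-de Sitter-Schwarzschild near infinity. For zero cosmological constant there are vacuum data on $\R^3$, of finite regularity, whose developments contain an exact Kerr exterior with its horizon; see Kehle and Unger \cite{KU} for slow rotation and Czimek \cite{Cz} for the extremal case. Here we consider the general question:

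\medskip
{\it Given an arbitrary vacuum region outside a system of horizons, is it part of a smooth vacuum initial data set on the ball?}
\medskip

We show that the answer is yes for all stable horizons, and hence for all outermost ones. If an AH metric with $R=-6$ is given outside finitely many stable minimal spheres in $\mathbf D$, then it extends to $\mathbf D$ with $R=-6$. In the theorem of Shi and Tam, the mass can be exactly $M$, and the metric can be exactly anti-de Sitter-Schwarzschild on a neighborhood of infinity which contains the three spheres (Corollary \ref{ball}). These are cases of Theorem \ref{main}, in which the data need not be time-symmetric, the cosmological constant $\Lambda$ is arbitrary, and the horizon need not be strictly stable. For $\Lambda<0$ the theorem holds in every dimension $n\ge3$, and the ball may be replaced by any compact manifold with the right boundary. Only a rigid family of horizons has to be excluded. For $n=3$ these have constant Gauss curvature $\Lambda$, and the time-symmetric statement can fail for them (Remark \ref{sharp}).

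As in \cite{M1} and \cite{ST}, we first fill in with matter and then remove the matter. For strictly stable minimal spheres, the first step rests on the collars of Mantoulidis and Schoen \cite{MS}; see \cite{CCM} for AH collars, and \cite{CM}, \cite{LM} for degenerate time-symmetric horizons with $\Lambda=0$. Ellithy, Kakkat and McCormick \cite{EKM} cap off certain strictly stable, totally geodesic marginally trapped spheres under the dominant energy condition, and they expect such caps to exist more generally. The main new point here is the treatment of rotating horizons which are only marginally stable. We perturb a vacuum cylinder over the horizon, and use a Bochner formula to show that the perturbation succeeds unless the horizon is in the rigid family.

For the second step Shi and Tam use the theorem of Lohkamp \cite{Lo} and a conformal change, which alters the exterior. Exact forms of Lohkamp's theorem were proved by Wan \cite{Wan} and by Mahamat and Rifford \cite{MR}, and a local one by Touati and Wan \cite{TW}. We need a local statement of this kind for the full constraint equations, and we include a proof. It combines known ideas: the high-frequency waves of Choquet-Bruhat \cite{CB}, the kernels supported in cones of Mao and Tao \cite{MT}, and the use of oscillations to remove linear obstructions, as in Czimek and Rodnianski \cite{CR}.

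The paper is arranged as follows. Section 2 contains the definitions and a rigidity result for stable horizons. In Section 3 we construct fill-ins satisfying the strict dominant energy condition. In Section 4 we state the main theorem and deform these fill-ins to vacuum ones.

\section{Stable horizons}

Fix $n\ge3$ and $\Lambda\in\R$. An initial data set consists of a metric $g$ and a symmetric two tensor $k$ on an $n$-manifold, both smooth up to the boundary. Put $\Phi(g,k)=(\mu,J)$, where
$$
\mu=\tfrac12\big(R+(\tr k)^2-|k|^2\big)-\Lambda,\qquad J=\dv k-d\tr k.
$$
The data are {\it vacuum} where $\Phi=0$, and we call them {\it strict} where $\mu>|J|$. For $n=3$, a metric with $R=-6$ gives vacuum data $(g,0)$ with $\Lambda=-3$, and vacuum data $(g,\pm g)$ with $\Lambda=0$. For AH ends and their mass we follow \cite{Wang}. The ends will never be changed.

On the product of a closed manifold $\Sigma$ with an interval, write
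\begin{equation}\label{split}
g=N^2dt^2+\gamma,\qquad
k=\kappa N^2dt^2+N(dt\otimes\omega+\omega\otimes dt)+p,
\end{equation}
where $N,\gamma,\kappa,\omega,p$ are tensors on $\Sigma$ depending on $t$. Let
$$
\nu=N^{-1}\p_t,\quad A=\frac{\p_t\gamma}{2N},\quad H=\tr_\gamma A,\quad P=\tr_\gamma p,\quad \theta^\pm=H\pm P.
$$
Let $J^\top$ be the part of $J$ tangent to $\Sigma$. With all operators taken with respect to $\gamma$, we have the standard formulas
\begin{equation}\label{constraints}
\begin{split}
\mu&=\tfrac12R_\gamma-\Lambda-N^{-1}\Delta N-|\omega|^2-N^{-1}\p_tH+\kappa P\\
&\qquad+\tfrac12\big(P^2-|p|^2-H^2-|A|^2\big),\\
J(\nu)&=N^{-2}\dv(N^2\omega)-N^{-1}\p_tP+\kappa H-\langle A,p\rangle,\\
J^\top&=N^{-1}\big(\p_t\omega+\dv(Np)-d(N\kappa)\big)+H\omega-dP.
\end{split}
\end{equation}

Now let $(X,g,k)$ be vacuum with compact boundary $\Sigma$, and let $\nu$ point into $X$. Define
$$
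L_\omega\phi=-\Delta\phi+2\omega(\nabla\phi)+\big(\tfrac12R_\gamma-\Lambda+\dv\omega-|\omega|^2\big)\phi.
$$

\begin{defi}
$\Sigma$ is \emph{admissible} if $\theta^+\le0$ and $L_\omega\phi\ge0$ for some function $\phi>0$. A component of $\Sigma$ is \emph{exceptional} if $\Lambda\le0$ and $\omega$ differs there by an exact form from a parallel form $\omega_0$ with
$$
\Ric_\gamma=2\omega_0\otimes\omega_0+\frac{2\Lambda}{n-1}\gamma.
$$
\end{defi}

Recall that $\Sigma$ is a marginally outer trapped surface (MOTS) if $\theta^+=0$. In that case, by (\ref{constraints}), the variation of $\theta^+$ in the direction $\phi\nu$ is $L_\omega\phi-\frac12|A+p|^2\phi$. The MOTS is {\it stable} if this is nonnegative for some $\phi>0$, which is true if it is outermost \cite{AMS}. Hence {\it every stable MOTS is admissible}. For $k=0$ the stable MOTS are the stable minimal hypersurfaces.

If $n=3$, then an exceptional component has $\omega_0=0$ and Gauss curvature $K\equiv\Lambda\le0$. In particular, {\it a two-sphere is never exceptional}.

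\begin{lemm}\label{gauge}
On each component of an admissible $\Sigma$ there are functions $u>0$ and $\beta_0$ and a constant $\lambda\ge0$ such that $\omega_0=\omega-d\beta_0$ satisfies
\begin{equation}\label{gauge1}
\dv(u^2\omega_0)=0,\qquad \tfrac12R_\gamma-\Lambda-u^{-1}\Delta u-|\omega_0|^2=\lambda.
\end{equation}
If $\omega=0$, we may take $\beta_0=0$.
\end{lemm}

\begin{proof}
The operator $L_\omega$ and its adjoint $L_{-\omega}$ have positive eigenfunctions with the same real eigenvalue $\lambda$, see \cite[Section 4]{AMS}. Write them as $e^{\beta_0}u$ and $e^{-\beta_0}u$. Integrating $L_\omega\phi\ge0$ against the second one gives $\lambda\ge0$. Since $L_\omega(e^\beta u)=e^\beta L_{\omega-d\beta}u$ for any $\beta$, we have $L_{\pm\omega_0}u=\lambda u$. The difference and the sum of these two equations give (\ref{gauge1}).
\end{proof}

With this notation, let $Y$ be the divergence free vector field dual to $u^2\omega_0$, let $V=u^2|\omega_0|^2$, and let
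\begin{equation}\label{E}
E=2u\nabla^2u-u^2\Ric_\gamma+2u^2\omega_0\otimes\omega_0+\big(2V-\tfrac12\Delta u^2\big)\gamma.
\end{equation}

\begin{prop}\label{rigid}
Suppose that $\Sigma$ is connected, $\lambda=0$, $Y$ is a Killing field, and $E=\alpha\gamma$ with a constant $\alpha\ge4\max V$. Then $\Sigma$ is exceptional.
\end{prop}

\begin{proof}
Put $w=u^2$, $Z=|Y|^2=wV$ and $\Lambda'=2\Lambda/(n-1)$. By (\ref{gauge1}), the sum of the first three terms in (\ref{E}) has trace $-2\Lambda w$. So $E=\alpha\gamma$ gives
\begin{gather}
\Ric_\gamma=2u^{-1}\nabla^2u+2\omega_0\otimes\omega_0+\Lambda'\gamma,\label{nh1}\\
\alpha=2V-\tfrac12\Delta w-\Lambda'w.\label{nh2}
\end{gather}
These are the equations of an extremal horizon. We first show that $Yw=0$, by an argument like the one in \cite{DL}. Let $\mathcal M=-\frac12\Delta-\Lambda'-2V/w$. Then $\mathcal Mw=\alpha-4V$. Applying $Y$ to (\ref{nh2}) and using $YZ=0$, we get $\mathcal M(Yw)=0$. Hence $\varphi=Yw/w$ satisfies
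$$
-\tfrac12\dv(w^2\nabla\varphi)+w(\alpha-4V)\varphi=0.
$$
Multiplying by $\varphi$ and integrating, we see that $\varphi$ is constant. Since $\int_\Sigma Yw=0$, it is zero.

It follows that $\nabla^2u(Y,Y)=\frac12\langle\nabla Z,\nabla u\rangle$. By (\ref{nh1}), the Bochner formula for $Y$ reads
$$
\tfrac12\Delta Z=|\nabla Y|^2-\tfrac12\langle\nabla Z,\nabla\log w\rangle-2V^2-\Lambda'Z.
$$
Substitute $Z=wV$ and eliminate $\Lambda'$ by (\ref{nh2}). Where $V>0$, we obtain
$$
\frac w2\Delta V+\Big\langle\nabla w-\frac{\nabla Z}{2V},\nabla V\Big\rangle
=\Big(|\nabla Y|^2-2\big|\nabla|Y|\big|^2\Big)+V(\alpha-4V).
$$
Both terms on the right are nonnegative, the first because $\nabla Y$ is skew-symmetric. By the strong maximum principle, either $Y\equiv0$, or $V$ is a positive constant and $|\nabla Y|^2=2|\nabla|Y||^2$. In both cases $-\frac12\Delta w-\Lambda'w=\alpha-2V$ is a nonnegative constant. Integration gives $\Lambda\le0$, and then $w$ is constant by the maximum principle. So $|Y|$ is constant and $Y$ is parallel. Now (\ref{nh1}) shows that $\Sigma$ is exceptional.
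\end{proof}

\section{Fill-ins with the strict dominant energy condition}

In this section we extend $(X,g,k)$ smoothly across $\Sigma$ by strict data. We begin with a smoothing lemma for corners, in the spirit of \cite{M2}. The function $\beta$ in it is the angle of a boost between the two sides.

\begin{lemm}\label{corner}
Let two data sets, an inner and an outer one, induce the same metric $\gamma$ on a common compact boundary $\Sigma$, and let $\nu$ point to the outer side. Suppose the inner data are strict, and the outer data are either strict or vacuum. Suppose that for some function $\beta$ on $\Sigma$,
\begin{equation}\label{corner1}
Q^\pm:=\theta^\pm_\inn-e^{\mp\beta}\theta^\pm_\out>0,\qquad
Q^+Q^->|\omega_\out-d\beta-\omega_\inn|^2.
\end{equation}
Then the inner data can be changed near $\Sigma$ so that they extend the outer data smoothly and are strict away from $\Sigma$. If the outer data are strict, the result is strict everywhere. If $\beta=0$ and $k=0$ on both sides, then the result has $k=0$.
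\end{lemm}

\begin{proof}
We use Gaussian coordinates, so $N=1$. First we extend the outer data, given for $t\ge0$, so that they are strict for small $t<0$. If they are strict, any smooth extension will do. If they are vacuum, any smooth extension has $|\mu|+|J|=O(|t|^j)$ for all $j$. There is then a smooth nonincreasing function $w(t)$, zero for $t\ge0$, with $w>|\mu|+|J|$ for small $t<0$. For example, let $w_0(s)=e^{-1/s}+\sup_{|t|\le s}(|\mu|+|J|)$, and average $w_0(r|t|)$ over $r$ against a smooth probability density supported in $[1,2]$. Let $F''=w$ with $F=0$ for $t\ge0$, and replace $\gamma(t)$ by $e^{-2F}\gamma(t)$. Since $|F|+|F'|=O(|t|w)$, this changes $\mu$ by $(n-1)w+O(|t|w)$ and $J$ by $O(|t|w)$. So the new data are strict for small $t<0$.

Cut the extended data at a small negative value of $t$, and perturb the inner metric so that the induced metrics agree again. Strictness and (\ref{corner1}) are open conditions. Thus we may assume that both sides are strict, and that both may be changed near $\Sigma$.

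Insert $\Sigma\times[0,\delta]$ between the two sides, and put $s=t/\delta$. Let $\chi(s)$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Let $\xi=\omega_\out-d\beta-\omega_\inn$. Choose smooth paths $A(s)$, $p(s)$ from the inner to the outer values of $A$, $p$ with
$$
\tr_\gamma\big(A(s)\pm p(s)\big)=e^{\pm\chi\beta}(\theta^\pm_\inn-sQ^\pm).
$$
Define data by (\ref{split}), using $p(s)$, the metrics $\gamma-2\delta\int_s^1A$, and
$$
\omega=\omega_\inn+s\xi+\chi\,d\beta,\qquad
\kappa=\delta^{-1}\chi'\beta+(1-s)\kappa_\inn+s\kappa_\out.
$$
By (\ref{constraints}), as $\delta\to0$,
\begin{align*}
\mu\pm J(\nu)&=-\p_t\theta^\pm\pm\kappa\theta^\pm+O(1)=\delta^{-1}e^{\pm\chi\beta}Q^\pm+O(1),\\
J^\top&=\p_t\omega-d\kappa+O(1)=\delta^{-1}\xi+O(1).
\end{align*}
So the inserted data are strict for small $\delta$. Add to the inner metric the tensor $-2\delta\int_0^1A$, multiplied by a fixed cutoff function which is $1$ near $\Sigma$. For small $\delta$ we obtain piecewise smooth strict data with $g\in C^{1,1}$ and $k\in C^{0,1}$.

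Finally, mollify in $t$ near the two interfaces, cutting off where the data are smooth. Then $(g,\p g,k)$ converges uniformly. The map $\Phi$ is affine in $(\p^2g,\p k)$, with coefficients depending continuously on $(g,\p g,k)$. So $\Phi$ of the mollified data differs from the mollification of $\Phi(g,k)$ by a uniformly small error. The condition $\mu\ge|J|+c$ is convex, and hence the mollified data are strict.
\end{proof}

The next lemma provides the innermost part of the fill-in. Its proof follows the collar construction of \cite{MS}.

\begin{lemm}\label{core}
Let $\Omega$ be a compact $n$-manifold with boundary. Assume that $\Lambda<0$, or that $n=3$ and $\Omega$ is a union of disjoint balls. Let $\gamma$ be a metric and $u>0$ a function on $\p\Omega$ with $R_\gamma-2u^{-1}\Delta u>2\Lambda$. Then $\Omega$ has a metric with $R>2\Lambda$ which induces $\gamma$ on $\p\Omega$ and has $H>0$ for the outward normal.
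\end{lemm}

\begin{proof}
Let $G=R_\gamma-2u^{-1}\Delta u$. The set $\mathcal I=\{r>0:\min G>2\Lambda r^2\}$ is an open interval. It contains $[1,\infty)$ if $\Lambda<0$, and $(0,1]$ if $\Lambda\ge0$. Given $r_0\in\mathcal I$, choose $r:[-1,0]\to\mathcal I$ with $r=r_0$ near $-1$, $r(0)=1$ and $r'(0)>0$. The metric $u^2dt^2+r(t/\ell)^2\gamma$, $-\ell\le t\le0$, has $R=r^{-2}G+O(\ell^{-2})>2\Lambda$ for large $\ell$, and $H>0$ at $t=0$. So it suffices to find a metric $\bar g$ on $\Omega$, of the form $u^2dt^2+\gamma$ near $\p\Omega$, such that $r_0^2\bar g$ has $R>2\Lambda$ for some $r_0\in\mathcal I$.

If $\Lambda<0$, take any such $\bar g$ and a large $r_0$. If $\Lambda\ge0$, we need $R_{\bar g}>0$, and then take a small $r_0$. On each boundary sphere write $\gamma=e^{2w}\gamma_0$, where $\gamma_0$ has curvature $1$. Let $\gamma_s=e^{2sw}\gamma_0$ for $0\le s\le1$. Then
\begin{align*}
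e^{2sw}\big(K_{\gamma_s}-u^{-s}\Delta_{\gamma_s}u^s\big)
&=1-s\Delta_{\gamma_0}(w+\log u)-s^2|d\log u|^2_{\gamma_0}\\
&\ge1-s+\tfrac12se^{2w}G>0.
\end{align*}
Hence $u^{2s}dt^2+\gamma_s$ has $R>0$ if $s=s(t)$ passes slowly enough from $0$ to $1$. Where $s=0$ it is a round cylinder, which we close by a rotationally symmetric cap with $R>0$.
\end{proof}

We now construct a collar which leads from $\Sigma$ inward to a hypersurface with $\theta^+<0$. When $\lambda=0$, its first order part is given by the following lemma. Primes denote derivatives in $t$.

\begin{lemm}\label{linear}
Let $\Sigma$ be connected, admissible and not exceptional, with $\lambda=0$. Then there are $t_0<0$ and smooth families of symmetric two tensors $a(t)$, $b(t)$ and one forms $\sigma(t)$ on $\Sigma$, $t_0\le t\le0$, such that, with $f=\tr a$:
\begin{enumerate}
\item[(i)] $a(0)=0$, $\tr b=0$ and $\sigma'=\dv b$.
\item[(ii)] $f'(0)>u|\sigma(0)|$ and $f'(t_0)<0\le f''(t_0)$ everywhere on $\Sigma$.
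\item[(iii)] $I(t):=\int_\Sigma\big(\langle E,a\rangle+2\sigma(Y)-f''\big)>0$ for all $t\in[t_0,0]$.
\end{enumerate}
If $\omega_0=0$, we may take $b=0$ and $\sigma=0$.
\end{lemm}

\begin{proof}
{\it Case 1.} Suppose there are symmetric two tensors $\hat a$, $\hat b$ with
$$
\int_\Sigma\tr\hat a=0,\qquad\tr\hat b=0,\qquad
\int_\Sigma\big(\langle E,\hat a\rangle+2(\dv\hat b)(Y)\big)=1.
$$
If $\omega_0=0$ we take $\hat b=0$. Let $t_0=-1$. Choose $F(t)$ with $F(0)=0$, $F'(0)>0>F''(0)$ and $F'(-1)<0\le F''(-1)$. Choose $\chi(t)$ positive on $[-1,0)$, constant near $-1$ and equal to $t^2$ near $0$. Put
$$
a=F\gamma+C\chi\hat a,\qquad b=C\chi'\hat b,\qquad\sigma=C\chi\dv\hat b.
$$
Then (i) and (ii) hold, and $I=C\chi+F\int_\Sigma\tr E-(n-1)|\Sigma|F''$. The sum of the last two terms is positive near $t=0$. So (iii) holds if the constant $C$ is large.

{\it Case 2.} Suppose there are no such $\hat a$, $\hat b$. Then $E=\alpha\gamma$ for a constant $\alpha$, and $Y$ is a conformal Killing field. Since $\dv Y=0$, it is a Killing field. By Proposition \ref{rigid}, $\alpha<4\max V$. For $\delta>0$ and a function $\zeta>0$ with $\int_\Sigma\zeta=1$, put
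$$
\sigma=\frac{\zeta\,\omega_0}{\sqrt{V+\delta}},\qquad
\rho=2\int_\Sigma\sigma(Y)=2\int_\Sigma\frac{\zeta V}{\sqrt{V+\delta}}\ge0.
$$
Then $u|\sigma|<\zeta$. If $\delta$ is small and $\zeta$ is concentrated near a maximum point of $V$, then $\rho^2>\alpha$. Choose $\rho_1<\rho$, with $\rho_1>\sqrt\alpha$ in case $\alpha\ge0$, and solve
$$
F''=\alpha F+\rho_1,\qquad F(0)=0,\qquad F'(0)=1.
$$
The function $y=F'$ satisfies $y''=\alpha y$, $y(0)=1$, $y'(0)=\rho_1$. It vanishes at some negative $t$: for $\alpha<0$ it oscillates, and for $\alpha\ge0$ this follows from $\rho_1>\sqrt\alpha$. At its largest negative zero we have $y'>0$. For $t_0$ slightly smaller than this zero, $F'(t_0)<0<F''(t_0)$. Take $b=0$ and $a=F\zeta\gamma/(n-1)$. Then $f=F\zeta$, so (i) and (ii) hold, and $I=\alpha F+\rho-F''=\rho-\rho_1>0$.
\end{proof}

\begin{theo}\label{strict}
Let $\Omega$ be a compact domain with smooth boundary $\Sigma$ in an $n$-manifold $\widehat X$ without boundary, and let $X=\widehat X\setminus\operatorname{int}\Omega$. Assume that $\Lambda<0$, or that $n=3$ and $\Omega$ is a union of disjoint balls. Let $(g,k)$ be vacuum data on $X$ such that $\Sigma$ is admissible and has no exceptional component. Then $(g,k)$ has a smooth extension to $\widehat X$ which is strict in $\operatorname{int}\Omega$. If $k=0$, the extension has $k=0$.
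\end{theo}

\begin{proof}
We construct a collar over each component of $\Sigma$, which we denote again by $\Sigma$. If $\lambda=0$, take $t_0,a,b,\sigma$ from Lemma \ref{linear}. If $\lambda>0$, take $t_0=-1$, $a=(t+t^2)\gamma$, $b=0$, $\sigma=0$, which satisfy (i) and (ii) of that lemma. For functions $v,\psi$ on $\Sigma\times[t_0,0]$ and small $\e>0$, consider the data (\ref{split}) given by
\begin{gather*}
N=u(1+\e v),\qquad\gamma_\e=\gamma+2\e a,\qquad\kappa=\e\psi'/u,\qquad p=\e b/u,\\
\omega_\e=\omega_0+\e(d\psi-f\omega_0-\sigma).
\end{gather*}
They have $H=\e f'/u+O(\e^2)$ and $P=O(\e^2)$. For $\e=0$ they have $\mu=\lambda$ and $J=0$, by (\ref{constraints}) and (\ref{gauge1}). So if $\lambda>0$, they are strict for small $\e$, and we take $v=\psi=0$.

Let $\lambda=0$, and put $\mathcal Dv=\dv(u^2\nabla v)$. By (\ref{constraints}) and $\sigma'=\dv b$,
\begin{equation}\label{expand}
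\begin{split}
u^2\mu&=\e(s_1-\mathcal Dv-2Y\psi)+O(\e^2),\\
u^2J(\nu)&=\e(s_2+\mathcal D\psi+2Yv)+O(\e^2),\qquad J^\top=O(\e^2),
\end{split}
\end{equation}
where $s_1,s_2$ do not involve $v,\psi$. We have $\int_\Sigma s_2=0$, because $\dv_{\gamma_\e}(N^2\omega_\e)$ vanishes for $\e=0$ and has integral zero with respect to $\gamma_\e$ for all $\e$. The variation formulas for $R_\gamma$ and $\Delta$ give
\begin{align*}
s_1={}&u^2\big(\dv\dv a-\Delta f-\langle\Ric_\gamma,a\rangle\big)
+2u\dv\big(a(\nabla u,\cdot)\big)-u\langle df,du\rangle\\
&+2u^2a(\omega_0,\omega_0)+2Vf+2\sigma(Y)-f''.
\end{align*}
Integrating by parts and using (\ref{E}), we find $\int_\Sigma s_1=I(t)$. The operators $\mathcal D\pm2Y$ are adjoint to each other, and their kernels consist of the constants. So we can solve
$$
(\mathcal D\pm2Y)(v\pm\psi)=s_1-I(t)/|\Sigma|\mp s_2
$$
uniquely with $v,\psi$ of mean zero, smoothly in $t$. Then (\ref{expand}) becomes $u^2\mu=\e I(t)/|\Sigma|+O(\e^2)$ and $J=O(\e^2)$. Thus the collar is strict for small $\e$.

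In both cases, for small $\e$ we have at $t=t_0$
\begin{equation}\label{innerend}
\theta^+<0,\qquad\tfrac12R_{\gamma_\e}-\Lambda-N^{-1}\Delta_{\gamma_\e}N>0.
\end{equation}
The first inequality holds since $f'(t_0)<0$. By (\ref{constraints}), the second quantity equals $\mu+|\omega_\e|^2+\e f''/u^2+O(\e^2)$, and $f''(t_0)\ge0$. At $t=0$ the induced metric is $\gamma$, and for small $\e$,
$$
P=0,\qquad H>\e|\sigma|,\qquad\omega_\e=\omega_0+\e(d\psi-\sigma).
$$
Fix such an $\e$.

We check (\ref{corner1}) at $t=0$, with the collar inside and $X$ outside. Take $\beta=\beta_0-\e\psi-c$ with a large constant $c$. Then $\omega_\out-d\beta-\omega_\inn=\e\sigma$. Since $\theta^+_\out\le0$, we have $Q^+\ge H_\inn$, while $Q^-\to H_\inn$ as $c\to\infty$. So (\ref{corner1}) holds.

By (\ref{innerend}) and Lemma \ref{core}, the inner ends of the collars bound a copy of $\Omega$ with strict data, $k=0$ and $H_\inn>0$. At this corner take $\beta=-c$. As $c\to\infty$ we have $Q^+\to\infty$ and $Q^-\to H_\inn$, so (\ref{corner1}) holds again. Applying Lemma \ref{corner} at both corners, we obtain the extension.

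If $k=0$ on $X$, then $\omega_0,b,\sigma,s_2$ and $\psi$ vanish, so the collar has $k=0$. At both corners $H_\inn>H_\out$, and (\ref{corner1}) holds with $\beta=0$.
\end{proof}

\section{AH metrics with $R=-6$ and vacuum fill-ins of horizons}

We can now prove the main result.

\begin{theo}\label{main}
Let $\Omega$ be a compact domain with smooth boundary $\Sigma$ in an $n$-manifold $\widehat X$ without boundary, $n\ge3$. Let $(g,k)$ be vacuum data with cosmological constant $\Lambda$ on $X=\widehat X\setminus\operatorname{int}\Omega$. Suppose that $\Sigma$ is a stable MOTS or, more generally, is admissible. Assume one of the following:
\begin{enumerate}
\item[(a)] $n=3$ and $\Omega$ is a union of disjoint balls.
\item[(b)] $\Lambda<0$ and no component of $\Sigma$ is exceptional.
\end{enumerate}
Then $(g,k)$ extends to smooth vacuum data on $\widehat X$. If $k=0$, the extension can be chosen with $k=0$, so that it has constant scalar curvature $2\Lambda$.
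\end{theo}

\begin{proof}
Two-spheres are not exceptional. So in both cases Theorem \ref{strict} gives an extension which is strict in $\operatorname{int}\Omega$. The theorem then follows from Proposition \ref{vacuum} below.
\end{proof}

The anti-de Sitter-Schwarzschild metric of mass $M>0$ is the metric $g_M=ds^2+r(s)^2g_{\SS^2}$ on $\R\times\SS^2$, where $r$ is even, is strictly increasing for $s>0$, and satisfies $r'^2=1+r^2-2M/r$.

\begin{coro}\label{ball}
Let $\mathbf D$ be the open unit ball in $\R^3$.
\begin{enumerate}
\item[(i)] Let $g$ be an AH metric with $R=-6$ on $\mathbf D$ with the interiors of finitely many disjoint closed balls removed. If the boundary spheres are stable minimal surfaces, then $g$ extends to a smooth complete AH metric on $\mathbf D$ with $R=-6$.
\item[(ii)] For any $M>0$ and $s_0\le0$ there is a smooth complete metric on $\mathbf D$ with $R=-6$ which, outside a relatively compact ball, is isometric to $(\{s\ge s_0\},g_M)$. It is AH with mass exactly $M$, and it is conformal to the hyperbolic metric outside a compact set. If $r(s_0)>2M$, it contains nested round spheres with mean curvature $-2$, $0$ and $2$.
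\end{enumerate}
\end{coro}

\begin{proof}
Use Theorem \ref{main} with $k=0$ and $\Lambda=-3$. In (ii), the sphere $s=s_0$ is admissible because $H=2r'/r\le0$ and $L_01=r^{-2}+3>0$. The three spheres are $s=0$ and the two spheres with $r=2M$. The metric $g_M$ is conformal to the hyperbolic metric outside a ball, see \cite{ST}.
\end{proof}

Theorem \ref{main}(a) also covers rotating horizons, including degenerate ones such as that of extremal Kerr-anti-de Sitter space, whose sections are stable with $\lambda=0$ \cite{Ma}. With $k=-g$ and $\Lambda=0$ it covers AH manifolds with $R=-6$ bounded by spheres with $H=2$ which are stable as MOTS. In that case we do not claim that $k=-g$ inside the balls.

It remains to remove the matter.

\begin{prop}\label{vacuum}
Let $z_0=(g_0,k_0)$ be smooth data on $\widehat X$ which are strict in $\operatorname{int}\Omega$ and vacuum on $X$. Then there are smooth vacuum data $(g,k)$ on $\widehat X$ which equal $z_0$ on $X$. If $k_0=0$, we can take $k=0$.
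\end{prop}

The proof needs some notation and two lemmas. Embed a neighborhood of $\Omega$ in a closed manifold, and extend $z_0$ to it. Let $\mathcal T$ be equal to $\Phi(z_0)$ on $\Omega$ and zero elsewhere; it is smooth. We look for $z$ with $z=z_0$ outside $\Omega$ and $\Phi(z)=\Phi(z_0)-\mathcal T$. From now on $\nabla$ and all norms refer to $g_0$. For $z=(g,k)$, let $\Gamma$ be the difference of the connections of $g$ and $g_0$, and let $\pi^j_i=g^{jl}k_{li}-(\tr_gk)\delta^j_i$. Then
\begin{equation}\label{div1}
\begin{split}
R_g={}&\nabla_l\big(g^{ij}\Gamma^l_{ij}-g^{il}\Gamma^j_{ij}\big)
-\Gamma^l_{ij}\nabla_lg^{ij}+\Gamma^j_{ij}\nabla_lg^{il}\\
&+g^{ij}\big(\Gamma^l_{ij}\Gamma^r_{lr}-\Gamma^l_{ir}\Gamma^r_{jl}+\Ric(g_0)_{ij}\big),\\
J_i={}&\nabla_j\pi^j_i+\Gamma^j_{jl}\pi^l_i-\Gamma^l_{ij}\pi^j_l.
\end{split}
\end{equation}
With $Dz=(\nabla g,k)$, this gives
\begin{equation}\label{div2}
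\Phi(z)=\nabla\cdot\big(\mathsf A(g)Dz\big)+\mathsf B(g)(Dz,Dz)+\mathsf C(g),
\end{equation}
where $\mathsf A,\mathsf B,\mathsf C$ depend smoothly on the point and on the value of $g$. Fix $q>n$ and let
$$
\cX=W^{1,2q}\times L^{2q},\qquad\cY=W^{-1,2q}.
$$
Since $W^{1,2q}\subset C^0$ and $L^q\subset\cY$, $\Phi$ is a $C^1$ map from an open subset of $\cX$ to $\cY$. Let $\cY_\Omega$ be the closed subspace of elements of $\cY$ supported in $\Omega$. If $k_0=0$, we use throughout only data with $k=0$, and only elements of $\cY$ whose second component is zero.

\begin{lemm}\label{waves}
There is a constant $C_0$ such that for each compact set $K_0\subset\operatorname{int}\Omega$ there is $\delta_0>0$ with the following property. Let $\mathcal K$ be a $C^2$ bounded set of smooth elements $e\in\cY$ supported in $K_0$ with $|e|\le\delta_0$, and let $\e>0$. Then there are smooth data $z_e=(g_e,k_e)$, $e\in\mathcal K$, equal to $z_0$ outside $\Omega$, with
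$$
|g_e-g_0|\le\e,\qquad|Dz_e|\le C_0,\qquad\|\Phi(z_e)-\Phi(z_0)+\mathcal T+e\|_\cY\le\e.
$$
The map $e\mapsto z_e$ is continuous from $C^2$ to $\cX$.
\end{lemm}

\begin{proof}
At a point of $\operatorname{int}\Omega$ the covector $J/\mu$ has length less than $1$, so it is interior to a simplex inscribed in the unit sphere. Hence near this point there are functions $\varphi_0,\dots,\varphi_n$ without critical points such that, with $\nu_j=d\varphi_j/|d\varphi_j|$, the pairs $(1,\nu_j)$ form a basis in which $\mathcal T$ has positive coefficients. Since $n\ge3$, there are also local symmetric two tensors $\tau_j$ with $|\tau_j|=1$, $\tr\tau_j=0$ and $\tau_j(\nu_j,\cdot)=0$.

Cover $\operatorname{int}\Omega$ by a locally finite family of such neighborhoods with multiplicity at most $n+1$, and take subordinate smooth compactly supported functions $\zeta_i$ with $\sum\zeta_i^2=1$. If $\delta_0\le1$ is small, the coefficients $c_{ij}$ of $\mathcal T+e$ in the $i$-th basis are positive on the support of $\zeta_i$. Choose $\chi\in C_c^\infty(\operatorname{int}\Omega)$ with $0\le\chi\le1$, $\chi=1$ on $K_0$ and $\|(1-\chi^2)\mathcal T\|_\cY\le\e/2$. For $I=(i,j)$ put $b_I=\chi\zeta_i\sqrt{c_{ij}}$. Only finitely many $b_I$ are not identically zero, and
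\begin{equation}\label{decomp}
\sum_Ib_I^2\,(1,\nu_I)=\chi^2\mathcal T+e.
\end{equation}
Multiplying the $\varphi_I$ by positive constants, we may assume that $|d\varphi_I|\ne|d\varphi_{I'}|$ on the intersection of the supports of $b_I$ and $b_{I'}$ whenever $I\ne I'$. For large $\ell$ let
$$
g_e=g_0+\sum_I\frac{2c\,b_I}{\ell|d\varphi_I|}\sin(\ell\varphi_I)\tau_I,\qquad
k_e=k_0+\sum_Ic'b_I\cos(\ell\varphi_I)\tau_I.
$$
Here $c=c'=\sqrt2$, except that we take $c=2$, $c'=0$ if $k_0=0$. Then, uniformly in $e$,
$$
Dz_e=Dz_0+\sum_Ib_IU_I\cos(\ell\varphi_I)+O(\ell^{-1}),\qquad U_I=(2c\,\nu_I\otimes\tau_I,\,c'\tau_I).
$$
At each point at most $(n+1)^2$ terms are nonzero, and $b_I^2\le\max_\Omega\mu+1$. This gives $|Dz_e|\le C_0$ for large $\ell$, with $C_0$ depending only on $z_0$.

From (\ref{div1}) one computes
$$
\nu_I\cdot\mathsf A(g_0)U_I=0,\qquad
\mathsf B(g_0)(U_I,U_I)=-\Big(\frac{c^2+c'^2}2,\ cc'\nu_I\Big).
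$$
In (\ref{div2}) we may replace $g_e$ by $g_0$ in the coefficients and drop the $O(\ell^{-1})$ term of $Dz_e$, with an error $O(\ell^{-1})$ in $\cY$. By the first identity, no term of order $\ell$ appears. By the second identity and (\ref{decomp}), the terms which do not oscillate add up to $\Phi(z_0)-\chi^2\mathcal T-e$. Every other term has the form $F\cos(\ell\varphi)$, where $F$ is bounded in $C^1$ and $\varphi$ is one of $\varphi_I$, $2\varphi_I$, $\varphi_I\pm\varphi_{I'}$. Since $d\varphi\ne0$ on the support of $F$, an integration by parts shows that this term is $O(\ell^{-1})$ in $\cY$. The lemma follows by fixing a large $\ell$.
\end{proof}

\begin{lemm}\label{correct}
Given $C_0$, there are $\e_0,C_1>0$, a compact set $K_0\subset\operatorname{int}\Omega$ and a linear smoothing operator $\Pi$, which maps $\cY_\Omega$ to smooth elements supported in $K_0$, with the following property. Let $z=(g,k)$ and $f\in\cY_\Omega$ be smooth, with $|g-g_0|\le\e_0$, $|Dz|\le C_0$ and $\|f\|_\cY\le\e_0$. Then there are a smooth $y$ supported in $\Omega$ and $\xi\in\cY_\Omega$ such that $z+y$ is a data set and
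$$
\Phi(z+y)=\Phi(z)+f+\Pi\xi,\qquad\|\xi\|_\cY\le C_1\|f\|_\cY.
$$
Moreover, $\xi$ depends continuously on $(z,f)\in\cX\times\cY$.
\end{lemm}

\begin{proof}
{\it Step 1: a parametrix.} For $y=(h,l)$ let
$$
\mathcal Py=\nabla\cdot(\mathsf A(g_0)Dy)=\big(\tfrac12\dv\dv\bar h,\ \dv\bar l\,\big),
$$
where the bar denotes the invertible map $h\mapsto h-(\tr h)g_0$. As in \cite{MT}, consider on $\R^n$ the kernel $K^{ij}=\chi(x/|x|)x^ix^j|x|^{-n}$, where $\chi$ is smooth, has integral $1$ and is supported in the upper hemisphere. Then $\p_jK^{ij}=\chi x^i|x|^{-n}$, and $\p_i\p_jK^{ij}$ is the Dirac measure. So for a function $f_0$ and a vector field $f_1$ with compact support, the symmetric tensors
$$
\bar h^{ij}=2K^{ij}*f_0,\qquad
\bar l^{ij}=\p_rK^{ri}*f_1^j+\p_rK^{rj}*f_1^i-\p_rK^{ij}*f_1^r
$$
satisfy $\frac12\p_i\p_j\bar h^{ij}=f_0$ and $\p_i\bar l^{ij}=f_1^j$.

Take a finite atlas in which each chart lies in $\operatorname{int}\Omega$, or misses $\Omega$, or represents $\Omega$ as $\{x^n\ge0\}$. Split $f=(f_0,f_1)$ by a partition of unity, apply these formulas to each piece with $K^{ij}$ cut off smoothly outside a small ball, and add the results. This defines $y=Sf=(S_1f,S_2f)$. Here $S_1$, $S_2$ and $\mathcal PS-1$ are pseudodifferential operators of orders $-2$, $-1$ and $-1$. If $f$ is supported in $\Omega$, so is $Sf$.

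Define $\Pi$ in the same way, by convolving the components of each piece with a mollifier of small scale $\varrho$ supported in $\{x^n>0\}$. It has the required support property. The operator $\Theta=1-\Pi$ is bounded on $\cY$ uniformly in $\varrho$. It has norm $O(\varrho^{1/2})$ from the Bessel potential space $H^{s,2q}$ to $H^{s-1/2,2q}$. Since $q>n$, we have $L^q\subset H^{-1/2,2q}$ and $H^{1/2,2q}\subset C^0$. Therefore
\begin{equation}\label{small}
\|\Theta\|_{L^q\to\cY}+\|S_1\Theta\|_{\cY\to C^0}\le C\varrho^{1/2}.
\end{equation}

{\it Step 2: existence.} For small $v\in\cY_\Omega$ let $\tilde z=(\tilde g,\tilde k)=z+Sv$ and
$$
\mathcal N(v)=\Phi(\tilde z)-\Phi(z)-v\in\cY_\Omega,\qquad\mathsf a=\mathsf A(\tilde g)-\mathsf A(g_0).
$$
By (\ref{div2}),
$$
\mathcal N'(v)\dot v=\nabla\cdot(\mathsf a\,DS\dot v)
+\nabla\cdot\big(\mathsf A'(\tilde g)[S_1\dot v]\,D\tilde z\big)+\mathcal E\dot v,
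$$
where $\|\mathcal E\dot v\|_{L^q}\le C\|\dot v\|_\cY$. The second term is bounded in $\cY$ by $C\|S_1\dot v\|_{C^0}$. The constants depend on $z$ only through $C_0$. By (\ref{small}),
$$
\|\Theta\mathcal N'(v)\Theta\|_{\cY\to\cY}\le C\big(\|\tilde g-g_0\|_{C^0}+\varrho^{1/2}\big).
$$
Fix $\varrho$ and $\e_0$ so small that this is at most $\frac12$ whenever $v=\Theta w$ with $\|w\|_\cY\le2\e_0$. By the contraction principle, the equation
$$
w+\Theta\mathcal N(\Theta w)=f
$$
has a solution $w\in\cY_\Omega$ with $\|w\|_\cY\le2\|f\|_\cY$, depending continuously on $(z,f)$. Put $v=\Theta w$, $y=Sv$ and $\xi=\mathcal N(v)-w$. Then $\Phi(z+y)-\Phi(z)=v+\mathcal N(v)=f+\Pi\xi$, and $\|\xi\|_\cY\le C_1\|f\|_\cY$.

{\it Step 3: smoothness.} Keep $v$ and $\mathsf a$ fixed. Let $\mathcal Q=\nabla DS$, an operator of order zero, and for $0\le s\le1$ let
$$
\mathcal L_s\eta=\eta+s\nabla\cdot(\mathsf a\,DS\eta)=\eta+s\,\mathsf a\mathcal Q\eta+s(\nabla\cdot\mathsf a)DS\eta.
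$$
If $\e_0$ is small, then $\mathcal L_s-1$ has norm at most $\frac12$ on $\cY$, and $\mathsf a\mathcal Q$ has norm at most $\frac12$ on $L^q$. By (\ref{div2}),
\begin{equation}\label{boot}
\begin{split}
\mathcal L_1v={}&\Phi(\tilde z)-(\mathcal PS-1)v-\nabla\cdot(\mathsf A(\tilde g)Dz)\\
&-\mathsf B(\tilde g)(D\tilde z,D\tilde z)-\mathsf C(\tilde g),
\end{split}
\end{equation}
and $\Phi(\tilde z)$ is smooth. Put $\cY_{-1}=\cY$ and $\cY_j=W^{j,q}$ for $j\ge0$. We show by induction that $v\in\cY_j$, and that $\mathcal L_s$ is invertible on $\cY_j$ uniformly in $s$. This is true for $j=-1$. Assume it for $j-1$. Then the right side of (\ref{boot}) is in $\cY_j$, and
$$
\|(\nabla\cdot\mathsf a)DS\eta\|_{\cY_j}\le C\|\eta\|_{\cY_{j-1}}.
$$
For $j=0$ both facts follow from H\"older's inequality. For $j\ge1$ they hold because $\tilde g\in W^{j+1,q}\subset C^j$, $D\tilde z\in W^{j,q}$, and $W^{j,q}$ is an algebra. Let $\mathcal Z$ be a product of $j$ covariant derivatives along smooth vector fields. Its principal symbol is scalar, so its commutator with $\mathsf a\mathcal Q$ is bounded from $\cY_{j-1}$ to $L^q$. Applying the bound for $\mathsf a\mathcal Q$ on $L^q$ to $\mathcal Z\eta$, we get for $\eta\in\cY_j$
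$$
\|\eta\|_{\cY_j}\le C\big(\|\mathcal L_s\eta\|_{\cY_j}+\|\eta\|_{\cY_{j-1}}\big)\le C'\|\mathcal L_s\eta\|_{\cY_j}.
$$
By the method of continuity, $\mathcal L_s$ is invertible on $\cY_j$. Since $\mathcal L_1v\in\cY_j$ and $\mathcal L_1$ is injective on $\cY$, we conclude that $v\in\cY_j$. Hence $v$ and $y$ are smooth on the whole closed manifold.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vacuum}]
Take $C_0$ from Lemma \ref{waves}, then $\e_0,C_1,K_0,\Pi$ from Lemma \ref{correct}, and then $\delta_0$ from Lemma \ref{waves}. Let
$$
\mathcal K=\{\Pi\xi:\xi\in\cY_\Omega,\ \|\xi\|_\cY\le\delta\},
$$
with $\delta>0$ so small that $|e|\le\delta_0$ for $e\in\mathcal K$. This set is convex. It is compact in $C^2$, because $\Pi$ is smoothing and $\cY_\Omega$ is reflexive. Let $z_e$ be given by Lemma \ref{waves} with $\e=\min(\e_0,\delta/C_1)$. Apply Lemma \ref{correct} to $z_e$ and $f=\Phi(z_0)-\mathcal T-e-\Phi(z_e)$. We obtain $y_e$ and $\xi_e$ with $\|\xi_e\|_\cY\le\delta$ and
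$$
\Phi(z_e+y_e)=\Phi(z_0)-\mathcal T-e+\Pi\xi_e.
$$
The map $e\mapsto\Pi\xi_e$ is continuous from $\mathcal K$ to itself. By Schauder's theorem it has a fixed point $e$. For this $e$, the data $z_e+y_e$ are smooth, vacuum on $\Omega$, and equal to $z_0$ outside $\Omega$. This also completes the proof of Theorem \ref{main}.
\end{proof}

\begin{rema}\label{sharp}
Exceptional components cannot be allowed in Theorem \ref{main}(b). Let $\gamma_0,\gamma_1$ be non-isometric metrics of curvature $-3$ on a closed orientable surface $F$ of genus $m\ge2$. Let $\widehat X=\R\times F$ and $\Omega=[0,1]\times F$. Give the two components of $X$ the product metrics $dt^2+\gamma_i$. They have $R=-6$ and stable minimal boundary. Suppose they had an extension with $R=-6$. By a theorem of Nunes \cite{Nu}, a two-sided locally area minimizing surface of genus $m'\ge2$ in it has area at least $4\pi(m'-1)/3$, and in case of equality it has a product neighborhood. An area minimizer in the homology class of $F$ has a component with nonzero degree over $F$, and so with genus at least $m$. Hence $\{0\}\times F$, which has area $4\pi(m-1)/3$, is a minimizer. Continuing the local splitting shows that the whole metric is a product. Then $\gamma_0$ and $\gamma_1$ are isometric, a contradiction. We have not decided whether this example has a vacuum extension with $k\ne0$.
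\end{rema}

\end{document}
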